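# Spectral dissection and decomposability for perturbations of arbitrary normal operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the spectral dissection theorem of Putinar and Yakubovich to trace class perturbations of arbitrary normal operators. For every normal $N$ and every trace class $K$, the operator $N+tK$ is a finite direct sum of operators with arbitrarily small spectra, for all $t\in\mathbb C$ outside a set of Hausdorff dimension at most one. If $K$ only lies in a Schatten class $S_p$ with $p<4$, then $N+tK$ is decomposable for all $t$ outside a polar set. The trace class, the dimension one and the exponent four are all sharp.

## 1. Introduction

Throughout, $N$ is a bounded normal operator with spectral measure $E$ on a separable complex Hilbert space $H$. The operator $K$ is compact, with singular values $s_n(K)$, and $T_t=N+tK$.

An operator $T$ is *decomposable* if for every finite open cover $\{U_j\}$ of $\sigma(T)$ one has $H=\sum H_j$, with closed invariant subspaces $H_j$ such that $\sigma(T|H_j)\subset U_j$.

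We call $T$ *finely dissectible* if for every $\varepsilon>0$ there exist:

- a grid of finitely many $\varepsilon$-Lipschitz graphs over the two coordinate axes, whose cells $\Delta$ have diameter less than $\varepsilon$ and cover $\sigma(T)$;
- a decomposition of $H$ into a topological **direct** sum of closed invariant subspaces $H_\Delta$ with $\sigma(T|H_\Delta)\subset\overline\Delta$.

This is the conclusion of the main theorem of [PY], for arbitrarily fine partitions. It implies decomposability. (The term "dissectible" in [PY, Definition 7.1] also includes a normalisation of the relative boundaries of the pieces, which we do not impose.)

### Known results

Putinar and Yakubovich [PY, Theorem 3.9] treat $K$ of finite rank. They dissect $N+K$ along curves that avoid both the zeros of the perturbation determinant and the "heavy squares" of the spectral measure. They find enough such curves when the measure satisfies their geometric condition (D) and the zero set has length zero [PY, Theorem 7.2]. Their Question 8.1 asks for a method that applies to arbitrary measures.

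Decomposability is also known in two other special situations. Radjabalipour and Radjavi [RR] treat Schatten class perturbations when $\sigma(N)$ lies on a smooth curve. For diagonalizable $N$, the work of [FJKP, FX] culminated in that of Gallardo-Gutiérrez and González-Doña [GG1, GG2]. They obtain spectral cuts and decomposability for trace class perturbations, under a logarithmic summability condition on the coefficients and countability of the point spectra.

Most recently, Guo, Jiang, Wang and Zhu [GJWZ] proved that every trace class perturbation of a subnormal operator has a nontrivial invariant subspace. For normal $N$ with $\dim_H\sigma(N)>1$ they obtain a hyperinvariant one. These theorems do not decompose the space, and they stop at the trace class.

### New results

For $K\in S_1$, write $K=AB^*$ with Hilbert–Schmidt operators $A,B:H'\to H$. Then $m=B^*E(\cdot)A$ is an $S_2$-valued measure of finite variation. For area-almost every $z$ put
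$$M(z)=\int\frac{dm(w)}{w-z},\qquad \Psi(z)=I+M(z).$$
In finite rank, $\Psi$ is the perturbation matrix of [PY]. Let $\gamma$ denote analytic capacity, and consider the following condition.

**(Z)** For every $\varepsilon>0$ there is an open set $G$ with $\gamma(G)<\varepsilon$ such that $\Psi^{-1}$ exists and is essentially bounded on $\mathbb C\setminus G$.

**Theorem 1.** *Let $N$ be any normal operator and let $K\in S_1$.*

*(a) If (Z) holds, then $N+K$ is finely dissectible.*

*(b) For all $t$ outside a set of Hausdorff dimension at most $1$, the function $I+tM$ satisfies (Z). For these $t$, the operator $N+tK$ is finely dissectible.*

The hypotheses of [PY, Theorem 7.2] imply (Z). Indeed, they make $\Psi$ bounded and continuous off an open set of small one-dimensional Hausdorff content, and the remaining zeros of $\det\Psi$ can be covered by another such set. Thus (a) removes both condition (D) and the finite rank assumption, which answers [PY, Question 8.1]. Part (b) shows that the remaining hypothesis almost always holds.

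**Theorem 2.** *Let $N$ be any normal operator, and suppose that $\sum_n n^{-3/4}s_n(K)<\infty$. This holds in particular if $K\in S_p$ with $p<4$. Then $N+tK$ is decomposable for all $t$ outside a set of logarithmic capacity zero. For these $t$, it is scalar or has a nontrivial hyperinvariant subspace.*

**Theorem 3 (sharpness).**

*(a) There are a normal $N$ and a rank one $K$ such that $N+tK$ is not finely dissectible for any real $t<-1$.*

*(b) For every sequence $s_n\downarrow0$ with $\sum s_n=\infty$, there are a unitary $N$ and an operator $K$ with $s_n(K)=s_n$ such that $N+tK$ is not finely dissectible whenever $\operatorname{Re}t>0$.*

*(c) There are a normal $N$ and $K\in S_4$ such that $N+tK$ is not decomposable whenever $|t|>1$.*

Exceptional values of $t$ are unavoidable in Theorem 2: a rank one perturbation turns the bilateral shift into the sum of a unilateral shift and its adjoint. We make no claim about invariant subspaces at exceptional values.

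The curves in Theorem 1 come from the following geometric result.

**Theorem 4.** *Let $G\subset\mathbb C$ be open with $\gamma(G)<\infty$, and let $0<L\le1$. There is an $L$-Lipschitz function $g:\mathbb R\to[0,CL^{-2}\gamma(G)]$ whose graph misses $G$. Here $C$ is absolute.*

Sections 2–5 prove Theorems 4 and 1. Section 6, which is independent of them, proves Theorem 2. Section 7 proves Theorem 3.

## 2. Tools

We write $D(z,r)$ for open discs and $|S|$ for area. The capacity $\gamma$ of a noncompact set is the supremum over its compact subsets.

Let $\tau$ be a compactly supported Hilbert-space-valued measure, with variation $|\tau|$ and finite total variation $\|\tau\|$. Put
$$\mathcal C_r\tau(z)=\int_{|w-z|>r}\frac{d\tau(w)}{w-z},\qquad \tau^*(z)=\sup_r\|\mathcal C_r\tau(z)\|+\sup_r\frac{|\tau|(D(z,r))}{r}.$$
The function $\tau^*$ is lower semicontinuous. The full integral $\mathcal C\tau$ converges absolutely almost everywhere. Set
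$$p_\tau(z,r)=\int\frac{r\,d|\tau|(w)}{(r+|w-z|)^2}\le C\sum_{k\ge0}2^{-k}\frac{|\tau|(D(z,2^kr))}{2^kr}\le C\tau^*(z).\tag{1}$$
For $|z'-z|\le r$, elementary estimates of the kernel give
$$|\tau|(\overline D(z,2r))\le9r\,p_\tau(z,r),\qquad\Big\|\int_{|w-z|>2r}\frac{d\tau(w)}{w-z'}-\mathcal C_{2r}\tau(z)\Big\|\le5p_\tau(z,r).\tag{2}$$
Integrating in $z'$ gives
$$\frac1{\pi r^2}\int_{D(z,r)}\|\mathcal C\tau(z')-\mathcal C_{2r}\tau(z)\|\,d^2z'\le Cp_\tau(z,r).\tag{3}$$

We use the following known results.

**(F1)** For Borel sets, $\gamma(\bigcup S_j)\le C\sum\gamma(S_j)$ (Tolsa [T1]). Also $\gamma(D(z,r))=r$, sets of length zero have capacity zero, and $\gamma$ is outer regular on compact sets.

**(F2)** One has $\gamma\{\tau^*>\lambda\}\le C\|\tau\|/\lambda$, and $\lim_{r\to0}\mathcal C_r\tau$ exists off a Borel set of capacity zero. The scalar case is due to Tolsa [T2]. For Hilbert-space-valued measures see [GJWZ, Lemmas 2.4 and 2.5]. The density term in $\tau^*$ is handled by the Vitali covering lemma.

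**(F3)** If $S$ is compact and $\gamma(S)<a$, there is a scalar measure $\tau$, supported off $S$, with $\|\tau\|<a$ and $\mathcal C\tau=1$ on $S$ (Garabedian duality; see [Ga]).

**(F4)** If $S$ is a compact subset of a rectifiable curve of length $\ell$, then $\gamma(S)\ge c\,\mathcal H^1_\infty(S)^{3/2}\ell^{-1/2}$, where $\mathcal H^1_\infty$ is Hausdorff content (Murai, Jones; see [T2, Chapter 4]).

**(F5)** A purely unrectifiable compact set of finite length has capacity zero (David [Da]).

**(F6)** Let $\Omega$ be a bounded Lipschitz Jordan domain with boundary $\Gamma$. Then $L^2(\Gamma)=\mathcal E_+\dotplus\mathcal E_-$, where $\mathcal E_+$ is the Smirnov class $E^2$ of $\Omega$, and $\mathcal E_-$ is that of the exterior, with value $0$ at infinity. These spaces are dual under $\int fg\,dz$. They are spanned by the fractions $(z-\lambda)^{-1}$ that they contain, and their elements have nontangential limits almost everywhere. If a finite measure $\nu$ satisfies
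$$\nu(D(z,r))\le Cr\qquad(z\in\Gamma,\ r>0),\tag{4}$$
then $\mathcal E_+$ embeds boundedly in $L^2(\nu|\overline\Omega)$, and $\mathcal E_-$ in $L^2(\nu|\Omega^c)$. See [CMM] and [PY, §2]. These statements extend coordinatewise to Hilbert-space-valued functions.

## 3. Proof of Theorem 4

We construct the graph as in Lipschitz percolation [DDGHS]. Its height is estimated by an extremal argument modelled on Tolsa's induction in [T1].

Put $\kappa=L/\sqrt{1+L^2}$. Call a vector $v$ *free* if $\operatorname{Im}v\le-\kappa|v|$, or equivalently $\operatorname{Im}v\le-L|\operatorname{Re}v|$. A *$G$-path* is an oriented polygonal path each of whose sides is free or contained in $G$. For $v\ne0$ let
$$\alpha(v)=\min\{\kappa,\ \kappa+\operatorname{Im}v/|v|\}.$$
A pair $(p,v)$ is a *crossing* if $\alpha(v)>0$ and some $G$-path joins $p$ to $p+v$ within $\overline D(p,|v|)$.

**Lemma 5.** *Every crossing satisfies $\gamma(G\cap\overline D(p,2|v|))\ge c\kappa^{1/2}\alpha(v)^{3/2}|v|$.*

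*Proof.* A given path uses only a compact part of $G$. We may therefore replace $G$ by a finite union of closed discs. Fix $R$, and let $c_*$ be the infimum of
$$\frac{\gamma(G\cap\overline D(p,2|v|))}{\alpha(v)^{3/2}|v|}$$
over all crossings with $|v|\le R$.

Free vectors form a convex cone, so the path of any crossing meets $G$. Hence $G\cap\overline D(p,2|v|)$ contains a disc of radius $\min(\rho,|v|/2)$, where $\rho$ is the least radius of the discs forming $G$. Thus $c_*>0$.

Choose a crossing with ratio less than $2c_*$, and rescale so that $|v|=1$. Put
$$\alpha=\alpha(v),\qquad S=G\cap\overline D(p,2),\qquad a=\gamma(S)<2c_*\alpha^{3/2}.$$
It suffices to prove that $a\ge c\kappa^{1/2}\alpha^{3/2}$.

*Step 1: localisation.* Take $\tau$ from (F3) with $\|\tau\|\le2a$. Let $O=\{\tau^*>\eta\}$, where $\eta$ is a small absolute constant. Then $O$ is open, $S\subset O$, and $\gamma(O)\le Ca$.

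For $q\in S$ put $r(q)=\operatorname{dist}(q,O^c)/16$. Since $r(q)\le Ca$, we may assume that $r(q)\le1/2$ for all $q$; otherwise $a\ge c$ and we are done.

Apply (2), with radius $18r(q)$, at a point of $O^c$ nearest to $q$. For $z\in S\cap\overline D(q,2r(q))$, it shows that the part of $\tau$ outside $D(q,4r(q))$ contributes at most $C\eta<1/2$ to $\mathcal C\tau(z)=1$. By (F2),
$$\gamma\big(G\cap\overline D(q,2r(q))\big)\le C|\tau|\big(D(q,4r(q))\big)\qquad(q\in G\cap\overline D(p,1)).\tag{5}$$

*Step 2: cutting the path.* Follow the path until it first meets $G$, at a point $q$. Continue until it first reaches a point $q+w$ with $|w|=r(q)$, and call this last portion a *piece*. Then repeat. Since $r$ is bounded below on $S$, we obtain finitely many pieces separated by free segments. The last piece may be unfinished.

Call a finished piece *active* if $\alpha(w)\ge\alpha/2$. An active piece is a crossing, so (5) gives
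$$c_*(\alpha/2)^{3/2}r(q)\le C|\tau|(D(q,4r(q))).$$
From the discs $D(q,4r(q))$ of the active pieces, select disjoint ones $D(q_j,4r_j)$ whose triples cover all of them. Then
$$\sum r_j\le\frac{Ca}{c_*\alpha^{3/2}}\le C.$$
So the active pieces and the unfinished piece each lie in one of finitely many closed discs $D_j\subset O$, whose diameters have sum at most $C$.

*Step 3: a short polygon.* Put $\kappa'=\kappa-\alpha/2\ge\kappa/2$. Replace every piece by its chord. This gives a polygon from $p$ to $p+v$ in which every side either lies in some $D_j$ or has displacement $w$ satisfying
$$\operatorname{Im}w+\kappa'|w|\le0.\tag{6}$$
Among all such polygons choose one with the fewest sides. By convexity, each $D_j$ contains at most one side. The sides contained in the discs therefore have total length at most $C$. Let $S'\subset O$ be their union. Summing imaginary parts and using (6), we see that the whole polygon has length at most $C/\kappa$.

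The real linear functional $l(w)=\operatorname{Im}w+\kappa'\operatorname{Re}(w\bar v)$ is nonpositive on vectors satisfying (6), while $l(v)\ge\alpha/2$. Hence $l(S')$ contains the interval between $l(p)$ and $l(p+v)$, and $\mathcal H^1_\infty(S')\ge c\alpha$. By (F4),
$$Ca\ge\gamma(O)\ge\gamma(S')\ge c\alpha^{3/2}\kappa^{1/2}.\qquad\square$$

To prove Theorem 4, let $W$ be the set of points reachable by $G$-paths from $\{\operatorname{Im}z\le0\}$. Suppose a path reaches height $h>0$. Let $p$ be its last point on the real axis, and let $p+v$ be the first later point with $|v|=h$. This is a crossing with $\alpha(v)=\kappa$. Lemma 5 gives $h\le C\kappa^{-2}\gamma(G)$.

Put $g(x)=\sup\{y:x+iy\in W\}$. Since $W$ is stable under adding free vectors, $g$ is $L$-Lipschitz. If a point of its graph lay in $G$, a small disc around that point would lie in $G$ and meet $W$. The disc would then lie in $W$, contrary to the definition of $g$. $\square$

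## 4. Proof of Theorem 1(a)

Let $T=N+AB^*$ and $\nu=\|E(\cdot)A\|_2^2+\|E(\cdot)B\|_2^2$.

### One cut

We integrate a formal resolvent along a curve, as in [FJKP, FX], and control it by Carleson embedding, as in [PY, Lemma 3.1]. The curve is allowed to carry spectral measure.

Let $\Omega$ and $\Gamma$ be as in (F6), with $\Gamma$ positively oriented, and assume (4). Fix a Borel set $\Delta$ with $\Omega\subset\Delta\subset\overline\Omega$. Let $P_\pm$ be the projections onto $\mathcal E_\pm$, and put $\mathcal I\varphi=\frac1{2\pi i}\int_\Gamma\varphi\,dz$.

For a measure $\tau$, put $\tau^+=\mathcal C(\tau|\Delta^c)$ in $\Omega$ and $\tau^-=\mathcal C(\tau|\Delta)$ outside $\overline\Omega$. When $\tau^\pm\in\mathcal E_\pm$, let $[\tau]$ be the sum of their boundary values.

Suppose that $|\tau|(S)\le\nu(S)^{1/2}\|E(S)x\|$ for all Borel $S$. By Cauchy–Schwarz and (F6),
$$\int_\Delta\|\varphi\|\,d|\tau|\le C\|x\|\,\|\varphi\|_{L^2(\Gamma)}$$
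for rational $\varphi\in\mathcal E_+$. By duality, $\tau^-\in\mathcal E_-$ with norm at most $C\|x\|$. The same argument applies to $\tau^+$. We can therefore define bounded maps
$$Fx=[B^*E(\cdot)x],\qquad\widetilde Fy=[\,\xi\mapsto\langle E(\cdot)A\xi,y\rangle\,],$$
with values in $L^2(\Gamma;H')$ and $L^2(\Gamma;(H')^*)$ respectively.

Define the bounded operator $J:L^2(\Gamma;H')\to H$ by
$$\langle J\varphi,y\rangle=\mathcal I\big((\widetilde Fy)\varphi\big).\tag{7}$$
Cauchy's formula gives
$$J\frac{\xi}{z-\lambda}=\begin{cases}(N-\lambda)^{-1}E(\Delta^c)A\xi,&\lambda\in\Omega,\\-(N-\lambda)^{-1}E(\Delta)A\xi,&\lambda\notin\overline\Omega.\end{cases}\tag{8}$$
Since $A$ is Hilbert–Schmidt and $F$ is bounded, $M_\Gamma=[m]$ exists in $L^2(\Gamma;S_2)$. Put $\Psi_\Gamma=I+M_\Gamma$.

**Proposition 6.** *Suppose that $\Psi_\Gamma$ and $\Psi_\Gamma^{-1}$ are essentially bounded on $\Gamma$. Then*
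$$P_\Delta=E(\Delta)+J\Psi_\Gamma^{-1}F$$
*is an idempotent commuting with $T$. The spectrum of $T$ on its range lies in $\overline\Omega$, and the spectrum of $T$ on its kernel lies in $\Omega^c$.*

*Proof.* Write $P=P_\Delta$ and $\Phi=\Psi_\Gamma^{-1}F$. The definitions give
$$FN=zF+B^*,\quad FA=M_\Gamma,\quad NJ=Jz+A\mathcal I,\quad B^*J=\mathcal IM_\Gamma.$$
Hence
$$\Phi T=z\Phi+B^*,\qquad TJ=Jz+A\mathcal I\Psi_\Gamma.\tag{9}$$
We also have
$$FE(\Delta)=P_-F,\qquad E(\Delta)J=JP_+,\qquad FJ=P_+\Psi_\Gamma-\Psi_\Gamma P_+.\tag{10}$$
The first identity holds by definition, and the second follows from (8). It suffices to check the third on $\varphi=\xi/(z-\lambda)$. By (8) and the resolvent identity,
$$FJ\varphi=\frac{m^+(z)-m^+(\lambda)}{z-\lambda}\xi=P_+(M_\Gamma\varphi)\qquad(\lambda\in\Omega),$$
$$FJ\varphi=-\frac{m^-(z)-m^-(\lambda)}{z-\lambda}\xi=-P_-(M_\Gamma\varphi)\qquad(\lambda\notin\overline\Omega).$$
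In the first case $P_+\varphi=0$, and in the second $P_+\varphi=\varphi$. This proves (10).

From (10),
$$FP=P_-\Psi_\Gamma\Phi+(P_+\Psi_\Gamma-\Psi_\Gamma P_+)\Phi=\Psi_\Gamma P_-\Phi.$$
Thus $\Phi P=P_-\Phi$, and
$$P^2=E(\Delta)+JP_+\Phi+JP_-\Phi=P.$$

For $\lambda\notin\overline\Omega$ put $R_\lambda=(N-\lambda)^{-1}E(\Delta)+J(z-\lambda)^{-1}\Phi$. By (8), (9) and Cauchy's formula,
$$R_\lambda(T-\lambda)=(T-\lambda)R_\lambda=P.$$
For $\lambda\in\Omega$, the operator $(N-\lambda)^{-1}E(\Delta^c)-J(z-\lambda)^{-1}\Phi$ satisfies the same identities with $I-P$ in place of $P$. These identities give the commutation and both spectral inclusions. $\square$

### The grid

By (Z) and (F2), there is an open set $G_0$ of arbitrarily small capacity off which $\nu^*$ is bounded and $\Psi^{\pm1}$ are essentially bounded. Let $G\supset G_0$ be the union of all open discs $D$ with $|D\cap G_0|>|D|/100$.

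We claim that $\gamma(G)\le C\gamma(G_0)$. Cover a compact subset of $G$ by finitely many of these discs. Choose a compact $S\subset G_0$ that occupies more than $1/100$ of each, and take $\tau$ from (F3). By (1) and (3), $\tau^*\ge c$ on each disc. The claim follows from (F2).

Fix $h>0$ and $L\le1/10$. If $\gamma(G_0)$ is small enough, Theorem 4 gives an $L$-Lipschitz graph missing $G$ in each of the strips
$$jh\le\operatorname{Im}z\le(j+\tfrac1{10})h,\qquad jh\le\operatorname{Re}z\le(j+\tfrac1{10})h.$$
By a *rectangle* $\Delta$ we mean the region between two horizontal and two vertical graphs. We take it half-open, so that it contains its top and right sides. Its interior is a Lipschitz Jordan domain whose boundary satisfies (4).

For $z$ on a horizontal side put $D_r=D(z+2ir,r)$. For $z$ on a vertical side put $D_r=D(z+2r,r)$. We claim that, for each measure $\tau$ used in defining $F$, $\widetilde F$ and $M_\Gamma$,
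$$\lim_{r\to0}\frac1{|D_r|}\int_{D_r}\|\mathcal C\tau(z')-[\tau](z)\|\,d^2z'=0\quad\text{for almost every }z\in\partial\Delta.\tag{11}$$

Consider the top side. The function $\tau^-$ converges uniformly on $D_r$ to its nontangential limit. The measure $\tau|\Delta^c$ gives no mass to this side, so its linear density is zero at almost every $z$ on it. By (3), the mean oscillation of $\mathcal C(\tau|\Delta^c)$ on $D(z,3r)$ tends to zero. On the disc $D(z-2ir,r)$ this function equals $\tau^+$ and converges to $\tau^+(z)$. So it also converges in mean to $\tau^+(z)$ on $D_r$. This proves (11) on the top side. On the bottom side, exchange the roles of $\Delta$ and $\Delta^c$. The vertical sides are treated in the same way.

Since $z\notin G$, the set $G_0$ occupies at most $9/100$ of $D_r$. By (11), $\Psi_\Gamma(z)$ is a limit of values of $\Psi$ at which the uniform bounds for $\Psi^{\pm1}$ hold. Proposition 6 therefore applies to every rectangle.

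Formula (11) also shows that the values of $Fx$, $\widetilde Fy$ and $\Psi_\Gamma$ on a side do not depend on the rectangle. If two adjacent rectangles form a rectangle, the integrals (7) over their common side cancel. Hence
$$P_{\Delta_1\cup\Delta_2}=P_{\Delta_1}+P_{\Delta_2}.$$
Two idempotents whose sum is idempotent annihilate each other, so the corresponding sum of ranges is direct.

A rectangle whose interior contains $\sigma(T)$ has $P_\Delta=I$, since $T$ has empty spectrum on the kernel. Split it into rows, and then split each row into cells. This gives the required decomposition, with cells of diameter at most $2h$. $\square$

## 5. Proof of Theorem 1(b)

The main step is a Sard-type lemma for Cauchy transforms.

**Lemma 7.** *Let $\phi:S_2\to\mathbb C$ be Lipschitz. For all $\lambda$ outside a set of Hausdorff dimension at most $1$, there are open sets of arbitrarily small capacity off each of which $|\phi(M)-\lambda|$ has a positive essential lower bound.*

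*Proof.* We may assume that $\phi$ is $1$-Lipschitz. Since $M(\infty)=0$, after excluding $\lambda=\phi(0)$ it suffices to work in a fixed large square $Q_0$. Fix $s\in(1,2)$ and $\eta\in(0,1)$. Constants $C$ may depend on $s$ and $\|m\|$, but not on $\eta$.

*Step 1: decomposing the measure.* Let $m_{\rm n}$ be the restriction of $m$ to a Borel set of capacity zero with largest possible $|m|$-measure. Split the rest as $m_{\rm r}+m_0$, according to whether the upper linear density of $|m|$ is positive or zero. Both of these measures vanish on sets of capacity zero.

The measure $m_{\rm r}$ lives on a set of $\sigma$-finite length. By (F5), it is carried by countably many $C^1$ Jordan curves and is absolutely continuous with respect to length. The measure $m_0$ vanishes on sets of finite length.

Choose finitely many of these curves, with union $Y$, so that $|m_{\rm r}|(Y^c)<\eta^2/4$. Recording whether a point is inside or outside each curve partitions $\mathbb C\setminus Y$ into finitely many *regions*, say $n$ of them.

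Approximate $m_{\rm r}|Y$ in total variation by a measure $m_1$ that is a sum of measures $R(w)\,dw$ on the curves, with $R$ rational and $S_2$-valued. Approximate $m_{\rm n}$ by its restriction $m_2$ to a compact set of capacity zero. We can arrange that $\tau=m-m_1-m_2$ satisfies
$$\|\tau-m_0\|<\eta^2/2,\qquad|\tau|(Y)\le1/n.$$
By Cauchy's formula, $\mathcal Cm_1$ is Lipschitz on the part of $Q_0$ in each region.

At $|m_0|$-almost every point, $\tau$ has density zero and, by (F2), a principal value. Egorov's theorem gives a compact $S$ and $r_0>0$ such that $|\tau|(S^c)<\eta^2$ and
$$|\tau|(D(z,r))\le\eta r,\qquad\|\mathcal C_r\tau(z)-\mathcal C_{r'}\tau(z)\|\le\eta\qquad(z\in S;\ r,r'<r_0).\tag{12}$$
Let $G$ be the union of $\{(\tau|S^c)^*>\eta\}$ and a small neighbourhood of $\operatorname{supp}m_2$. Then $\gamma(G)\le C\eta$, and $\mathcal Cm_2$ is Lipschitz on $Q_0\setminus G$.

*Step 2: small scales.* For $z\notin G$ and $r<r_0/2$ we have
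$$|\tau|(D(z,r))\le3\eta r.\tag{13}$$
Moreover, for all sufficiently small $r$ and almost every $z\notin G$,
$$\|\mathcal C\tau(z)-\mathcal C_r\tau(z)\|\le C\eta.\tag{14}$$
To see this, let $d=\operatorname{dist}(z,S)$, attained at $z_0$. If $d=0$, use (12). If $d>r$, the difference involves only $\tau|S^c$ and is at most $2\eta$. If $0<d\le r$, then (2) gives
$$\mathcal C_r\tau(z)=\mathcal C_{2r}\tau(z_0)+O(\eta),\qquad\mathcal C_{d/2}\tau(z)=\mathcal C_{2d}\tau(z_0)+O(\eta).$$
Now use (12), and the previous case with radius $d/2$.

*Step 3: squares.* Tile $Q_0$ by squares of small side $\delta$. Keep those squares $Q$ that contain a point $z_Q\notin G$. Put
$$\tau_Q=\tau|\overline D(z_Q,4\delta),\qquad\rho_Q=5p_\tau(z_Q,2\delta)+C'\delta.$$
Here $C'>0$ is independent of $\delta$ and is large enough to account for the Lipschitz parts. For each region $j$ meeting $Q$, the estimates (2), (13) and (14) give a number $\lambda_{Q,j}$ such that
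$$|\phi(M(z))-\lambda_{Q,j}|\le\rho_Q+\|\mathcal C\tau_Q(z)\|,\qquad\|\mathcal C\tau_Q(z)\|\le C_1\eta,\tag{15}$$
for almost every $z\in Q\setminus G$ in that region.

We claim that, for small $\delta$,
$$\sum_{Q,j}\big(\delta\rho_Q^s+\eta^{s-1}\|\tau_Q\|\big)\le C\eta^{s-1}.\tag{16}$$
Let $\theta_{k,Q}=|\tau|(D(z_Q,2^k\delta))/(2^k\delta)$. Counting overlaps gives $\delta\sum_Q\theta_{k,Q}\le C2^k\|\tau\|$. By (13), $\theta_{k,Q}\le3\eta$ when $2^k\delta<r_0/2$. The larger scales contribute $O(\delta)$ to $\rho_Q$. So (1) and Minkowski's inequality give
$$\Big(\delta\sum_Q\rho_Q^s\Big)^{1/s}\le C\sum_k2^{-k}\big(\eta^{s-1}2^k\|\tau\|\big)^{1/s}+o(1)\qquad(\delta\to0).$$
The series converges because $s>1$. Also $\sum_Q\|\tau_Q\|\le C\|\tau\|$.

If we sum only over squares meeting $Y$, then in the $k$th term $\|\tau\|$ can be replaced by the mass of the $2^{k+2}\delta$-neighbourhood of $Y$. By dominated convergence, the limiting bounds for these squares hold with $|\tau|(Y)\le1/n$ in place of $\|\tau\|$. These squares are counted at most $n$ times in (16), and all others once. This proves (16).

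*Step 4: averaging in $\lambda$.* Put $d_{Q,j}=|\lambda-\lambda_{Q,j}|$, and enlarge $G$ as follows.

- If $d_{Q,j}\le4\rho_Q$, add the disc $D(z_Q,2\delta)$.
- If $4\rho_Q<d_{Q,j}\le4C_1\eta$, add the set $\{\tau_Q^*>d_{Q,j}/4\}$.

By (15), $|\phi(M)-\lambda|\ge2C'\delta$ almost everywhere on the rest of $Q_0$. By (F1) and (F2), the enlarged open set has capacity at most $C(\eta+w_\eta(\lambda))$, where
$$w_\eta(\lambda)=\sum_{Q,j}\Big(\delta\,\mathbf 1_{\{d_{Q,j}\le4\rho_Q\}}+\frac{\|\tau_Q\|}{d_{Q,j}}\mathbf 1_{\{0<d_{Q,j}\le4C_1\eta\}}\Big).$$

Let $\mu$ be any measure with $\mu(D(\lambda,r))\le r^s$ for all discs. Then (16) gives $\int w_\eta\,d\mu\le C\eta^{s-1}$. Hence $w_{2^{-k}}\to0$ $\mu$-almost everywhere. By Frostman's lemma, the Borel set where this convergence fails has zero $s$-dimensional Hausdorff measure. Since $s\in(1,2)$ was arbitrary, the lemma follows. $\square$

Next, there are countably many Lipschitz functions $\phi_j:S_2\to\mathbb C$ such that every nonzero eigenvalue of every $X\in S_2$ equals some $\phi_j(X)$. To see this, consider the pairs $(X,\lambda)$ in which $\lambda\neq0$ is an eigenvalue of algebraic multiplicity $k$. Near such a pair $(X_0,\lambda_0)$, let $\Pi(X)$ be the Riesz projection for a small circle around $\lambda_0$. The function $k^{-1}\operatorname{tr}(X\Pi(X))$ is Lipschitz near $X_0$, and it equals $\lambda$ for all nearby pairs of multiplicity $k$. Extend it to a Lipschitz function on $S_2$, and apply Lindelöf's theorem for each $k$.

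Suppose that $\lambda=-1/t$ avoids the exceptional sets of all the $\phi_j$. This excludes a set of $t$ of dimension at most $1$. Fix $\varepsilon>0$.

Choose finite rank orthogonal projections $\Pi_k$ on $S_2$ with $\|(I-\Pi_k)m\|\le4^{-k}\varepsilon$. The open set
$$G_0=\{m^*>1/\varepsilon\}\cup\bigcup_k\{((I-\Pi_k)m)^*>2^{-k}\}$$
has capacity at most $C\varepsilon$. Off it, $M$ takes its values almost everywhere in a compact set $\mathcal K\subset S_2$.

Lemma 7 gives open sets $G_j$ with $\gamma(G_j)<2^{-j}\varepsilon$, off which $|\phi_j(M)-\lambda|\ge\delta_j>0$ almost everywhere. Off $\bigcup_{j\ge0}G_j$, the values of $M$ therefore lie almost everywhere in the compact set
$$\{X\in\mathcal K:\ |\phi_j(X)-\lambda|\ge\delta_j\text{ for all }j\}.$$
On this set $I+tX$ is invertible, and by compactness the inverses are uniformly bounded. This proves (Z) for $I+tM$. $\square$

## 6. Proof of Theorem 2

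An operator $T$ has Bishop's property $(\beta)$ if, for analytic $H$-valued functions $f_k$ on any open set, locally uniform convergence $(T-z)f_k\to0$ implies locally uniform convergence $f_k\to0$. The operator $T$ is decomposable if and only if both $T$ and $T^*$ have $(\beta)$; see [LN, Chapter 2].

For a subspace $V\subset H$ put
$$Z_n(T,V)=\{z:\ \|(T-z)x\|<e^{-n/8}\text{ for some unit vector }x\in V\},$$
and let
$$a_n(T)=\sup_{\dim V\le n}|Z_n(T,V)|^{1/2}.$$

**Lemma 8.** *If $\sum_ka_{2^k}(T)<\infty$, then $T$ has $(\beta)$.*

*Proof.* We adapt Domar's chain argument [Do]. Let $f$ be analytic near $\overline D(z_0,2\rho)$, with $\|(T-z)f\|\le1$ on this disc. Put $u=\log\|f\|$ and $r_n=a_n(T)+1/n$.

We claim the following for all large $n$, independently of $f$: if $u(z_1)\ge n/2$ and $\overline D(z_1,er_n)\subset D(z_0,2\rho)$, then $u>n$ somewhere in $\overline D(z_1,er_n)$.

Suppose not. By subharmonicity, $u>n/4$ on at least a third of $D(z_1,r_n)$. By Cauchy's estimates, the Taylor polynomial $q$ of $f$ at $z_1$ of degree $n-1$ satisfies $\|f-q\|\le2$ on this disc. So on a set of area at least $\pi r_n^2/3>a_n(T)^2$ we have
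$$\|(T-z)q(z)\|\le C,\qquad\|q(z)\|\ge e^{n/4}-2.$$
The values of $q$ lie in a space of dimension at most $n$. For large $n$ this contradicts the definition of $a_n(T)$, and the claim follows.

Choose a large $k_0$ with $e\sum_{k\ge k_0}r_{2^k}<\rho$. If $u\ge2^{k_0-1}$ somewhere in $D(z_0,\rho)$, iterating the claim makes $u$ unbounded in $D(z_0,2\rho)$, which is impossible. By homogeneity,
$$\sup_{D(z_0,\rho)}\|f\|\le C\sup_{D(z_0,2\rho)}\|(T-z)f\|.\qquad\square$$

Let $\mathrm n(\lambda;X)$ be the number of singular values of $X$ exceeding $\lambda$. Put $f_z=|N-z|^{-1/2}$. Any fixed finite-dimensional subspace lies in the domain of $f_z$ for almost every $z$.

**Lemma 9.** *For $A$ of finite rank, $\int\mathrm n(\lambda;f_zA)\,d^2z\le C\lambda^{-4}\|A\|_4^4$.*

*Proof.* This is Cwikel's argument [Cw]. Let $f^{(k)}$ be the spectral part of $f_z$ with values in $(2^{k-1},2^k]$. Let $A^{(l)}$ be the part of the Schmidt decomposition $A=\sum\alpha_j\langle\cdot,e_j\rangle u_j$ with $\alpha_j\in(2^{l-1},2^l]$.

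For fixed $k+l$, the operators $f^{(k)}A^{(l)}$ have orthogonal ranges and orthogonal initial spaces. Hence $\|\sum_{k+l\le0}f^{(k)}A^{(l)}\|\le2$. The remaining part $R_z$ of $f_zA$ satisfies
$$\int\|R_z\|_2^2\,d^2z\le\sum_j\alpha_j^2\iint_{|w-z|<4\alpha_j^2}\frac{d\langle E(w)u_j,u_j\rangle}{|w-z|}\,d^2z=8\pi\|A\|_4^4.$$
Since $\mathrm n(3;f_zA)\le\|R_z\|_2^2$, the lemma follows by scaling $A$. $\square$

For $X$ of finite rank put
$$\Lambda(X)=\sum_{s_j(X)>1/2}\log(1+2s_j(X)).$$

**Lemma 10.** *Let $S\subset\overline D(0,1/4)$ be compact, with logarithmic capacity $e^{-v}>0$. Let $t_1,\dots,t_n$ be Fekete points of $S$, with $n\ge2$. Then $I+t_iX$ is bounded below by $\frac12e^{-n/16}$ for all but at most $Cv\Lambda(X)$ indices $i$.*

*Proof.* Write $\Lambda=\Lambda(X)$. Split $X=X_1+X_2$, where $X_1$ carries the singular values exceeding $1/2$. For $|t|\le1$ put
$$d(t)=\det\big(I+t(I+tX_2)^{-1}X_1\big).$$
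For $Y$ of finite rank, both $|\det(I+Y)|$ and $|\det(I+Y)|\,\|(I+Y)^{-1}\|$ are at most $\prod(1+s_j(Y))$; see [GK, Chapter V]. Therefore
$$d(0)=1,\qquad|d|\le e^\Lambda,\qquad\|(I+tX)^{-1}\|\le2e^\Lambda/|d(t)|.$$

By Jensen's formula, $d$ has at most $\Lambda/\log2$ zeros $\zeta$ in $\overline D(0,1/2)$. Divide out their Blaschke factors and apply Harnack's inequality. This gives
$$0\le\log\frac{e^\Lambda}{|d(t)|}\le3\Lambda+\sum_\zeta\log\frac2{|t-\zeta|}\qquad(|t|\le1/4).\tag{17}$$

For each $\zeta$, discard a Fekete point $t_j$ nearest to it. Then $|t_i-\zeta|\ge|t_i-t_j|/2$ for all $i$. The extremal property of Fekete points gives
$$\prod_{i\ne j}|t_j-t_i|=\max_{t\in S}\prod_{i\ne j}|t-t_i|\ge e^{-v(n-1)}.$$
Since $v\ge\log4$, the sum of (17) over the retained points is at most $Cnv\Lambda$. So at most $Cv\Lambda$ of them have $e^\Lambda/|d(t_i)|>e^{n/16}$. $\square$

We now prove Theorem 2. By scaling, it suffices to treat $|t|<1/4$, with $\|N\|+\|K\|\le1$. Put
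$$\varepsilon_n^2=\frac1n\Big(1+\sum_{j\le n^2}s_j(K)^2\Big).$$
Grouping the singular values in blocks $4^l\le j<4^{l+1}$, we get from the hypothesis
$$\sum_k\varepsilon_{2^k}\le C+C\sum_l2^{l/2}s_{4^l}(K)<\infty.\tag{18}$$

**Claim.** If $a_n(T_t)>a>0$ for all $t$ in a set $S$ as in Lemma 10, then $a^2\le Cv\varepsilon_n^2$.

For each Fekete point $t_i$ choose $V_i$, of dimension at most $n$, such that $Z_i=Z_n(T_{t_i},V_i)$ has area greater than $a^2$. Note that $Z_i\subset D(0,2)$. Put
$$V=\sum V_i,\qquad W=V+NV+KV.$$
Then $\dim V\le n^2$ and $\dim W\le3n^2$. Let $P_V$ be the orthogonal projection onto $V$. Use the polar decomposition to write $KP_V=AB^*$, with $A$ and $B$ of finite rank and
$$\|A\|_4^4=\|B\|_4^4=\|KP_V\|_2^2\le n\varepsilon_n^2.$$

For almost every $z$, the operator $U_z=(N-z)|N-z|^{-1}$ is unitary and we can define
$$X(z)=U_z^*(f_zA)(f_zB)^*.$$
We have $\mathrm n(\lambda;X(z))\le\mathrm n(\sqrt\lambda;f_zA)+\mathrm n(\sqrt\lambda;f_zB)$. By Lemma 9, $\int\mathrm n(\lambda;X(z))\,d^2z\le C\lambda^{-2}n\varepsilon_n^2$. Integrating over $\lambda\ge1/2$ gives
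$$\int\Lambda(X(z))\,d^2z\le Cn\varepsilon_n^2.\tag{19}$$

Let $b(z)=\|f_z|W\|$. Summing over an orthonormal basis of $W$ gives $\int_{D(0,2)}b^2\le Cn^2$. Thus $b^2\le\frac12e^{n/16}$ on $D(0,2)$, outside a set $Z_0$ of area at most $Cn^2e^{-n/16}$.

Let $z\in Z_i\setminus Z_0$, with corresponding unit vector $x\in V_i$. Put $y=|N-z|^{1/2}x$. Since $Kx=AB^*x$, we have
$$U_z(I+t_iX(z))y=f_z(T_{t_i}-z)x,\qquad1=\langle y,f_zx\rangle\le b(z)\|y\|.$$
Because $(T_{t_i}-z)x\in W$, it follows that
$$\|(I+t_iX(z))y\|<b(z)^2e^{-n/8}\|y\|\le\tfrac12e^{-n/16}\|y\|.$$
By Lemma 10, almost every $z\notin Z_0$ belongs to at most $Cv\Lambda(X(z))$ of the sets $Z_1,\dots,Z_n$. Integrating and using (19), we obtain
$$n\big(a^2-Cn^2e^{-n/16}\big)\le Cvn\varepsilon_n^2.$$
This proves the Claim.

The functions $t\mapsto a_n(T_t)$ are lower semicontinuous. So the set
$$\mathcal B=\Big\{|t|<1/4:\ \sum_ka_{2^k}(T_t)=\infty\Big\}$$
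is Borel. Suppose it has positive logarithmic capacity. Then it carries a probability measure $\mu$ whose logarithmic potential is bounded above, namely the equilibrium measure of a suitable compact subset.

For compact $S\subset\overline D(0,1/4)$ with $\mu(S)>0$, the energy of the normalised restriction $\mu|S$ shows that $v\le C/\mu(S)$. The Claim now gives
$$\mu\{t:a_n(T_t)>a\}\le C\varepsilon_n^2/a^2,\qquad\text{so}\qquad\int a_n(T_t)\,d\mu(t)\le C\varepsilon_n.$$
By (18), this contradicts $\mu(\mathcal B)=1$.

By Lemma 8, $T_t$ has $(\beta)$ outside a set of logarithmic capacity zero. The same holds for $T_t^*=N^*+\bar tK^*$. This proves decomposability.

A decomposable operator whose spectrum has at least two points has nontrivial spectral subspaces, and these are hyperinvariant. If $\sigma(T_t)=\{\lambda\}$, then the essential spectrum of $N$ is contained in $\{\lambda\}$. In that case $T_t-\lambda$ is compact, and Lomonosov's theorem applies. $\square$

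## 7. Proof of Theorem 3

**(a)** Let $N$ be multiplication by $w$ on $L^2(\mathbb D,d^2w/\pi)$. Put $u(w)=w$ and $Kx=\langle x,1\rangle u$. For $t<-1$, let $\Gamma$ be the circle $|z|^2=1+1/t$, and define
$$Yx(z)=\frac1\pi\int_{\mathbb D}\frac{x(w)}{w-z}\,d^2w\qquad(z\in\Gamma).$$
The Cauchy transform maps $L^2(\mathbb D)$ into $W^{1,2}(\mathbb D)$. So $Y$ is bounded into the Sobolev space $H^{1/2}(\Gamma)\subset L^4(\Gamma)$. We have $Yu=1-|z|^2=-1/t$ and $YNx=zYx+\langle x,1\rangle$. Hence $YT_t=zY$.

Let $P$ be an idempotent commuting with $T_t$. Put $f=-tYPu$ and $Y'=YP-fY$, which is bounded into $L^2(\Gamma)$. Then $Y'T_t=zY'$ and $Y'u=0$, so $Y'N=zY'$. The two normal operators in this identity have mutually singular spectral measures. By the Fuglede–Putnam theorem, $Y'=0$.

Thus $YP=fY$, and $f^2=f$. A characteristic function in $H^{1/2}(\Gamma)$ is constant. So in any finite decomposition $I=\sum P_j$ into idempotents commuting with $T_t$, one of them satisfies $YP_j=Y$.

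If $\lambda\notin\sigma(T_t|P_jH)$, solve $(T_t-\lambda)x=P_ju$. Then $(z-\lambda)Yx=-1/t$ with $Yx\in L^2(\Gamma)$, which forces $\lambda\notin\Gamma$. The spectrum of this summand therefore contains all of $\Gamma$.

**(b)** On $\ell^2(\mathbb Z)$ let $Ne_j=e_{j+1}$. Let $Ke_j=s_je_{j+1}$ for $j\ge1$, and $Ke_j=0$ otherwise. For $\operatorname{Re}t>0$ put $\beta_j=\prod_{1\le i<j}(1+ts_i)$. Then $\beta_j=1$ for $j\le1$, and $|\beta_j|\to\infty$ as $j\to+\infty$.

An idempotent $P$ commuting with $T_t$ has a matrix of the form
$$\langle Pe_j,e_l\rangle=c_{l-j}\beta_l/\beta_j.$$
Its block with $j,l\le0$ is a bounded Toeplitz matrix $Q$, so $\varphi=\sum c_n\zeta^n$ belongs to $L^\infty(\mathbb T)$. The equation $P^2=P$ gives $\varphi^2=\varphi$. In particular $Q$ is self-adjoint.

The Hankel matrix $R=(c_{l-j})_{l\ge1,\,j\le0}$ is a block of $P$ multiplied by the compact operator $\operatorname{diag}(1/\beta_l)$. Thus $Q-Q^2=R^*R$ is compact, and $\sigma(Q)$ is countable. By the Hartman–Wintner theorem, $\sigma(Q)=[\operatorname{ess\,inf}\varphi,\operatorname{ess\,sup}\varphi]$. Hence $\varphi$ is constant, and $P$ is $0$ or $I$. Since $\sigma(T_t)\supset\mathbb T$, the operator $T_t$ is not finely dissectible.

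**(c)** The obstruction is quasianalyticity, as in the example in [PY, §7]. Here we produce it for all $|t|>1$ at once.

For $b\ge1$ put $\tau_b=1/(b\log(b+1))$. On $\{\pm1\}^b$, with uniform probability, let $Y_b=\tau_b(\epsilon_1+\dots+\epsilon_b)$. Let
$$H=\bigoplus_{b\ge1}L^2(\{\pm1\}^b\times\mathbb T),$$
and let $N$ act on the $b$th summand as multiplication by $e^{Y_b+i\theta}$. It is normal, and it is bounded because $b\tau_b$ is bounded.

For $a\in\mathbb Z$ put
$$\omega_b(a)=\mathbb Ee^{-2aY_b}=\cosh^b(2a\tau_b),\qquad g_{a,b}=\frac{e^{-aY_b+ia\theta}}{\omega_b(a)},\qquad h_{a,b}=Ng_{a,b}-g_{a+1,b}.$$
Each of the families $(g_{a,b})$ and $(h_{a,b})$ is orthogonal. We have $\|g_{a,b}\|^2=1/\omega_b(a)$ and $\langle Ng_{a,b},g_{a+1,b}\rangle=1/\omega_b(a+1)$. It follows that
$$\frac{\|h_{a,b}\|^2}{\|g_{a,b}\|^2}=\frac{\omega_b(a)}{\omega_b(a+1)}\left[\Big(1+\frac{\sinh^2(2\tau_b)}{\cosh^2(2a\tau_b)}\Big)^b-1\right]\le\frac{Cb\tau_b^2}{\cosh^2(2a\tau_b)}.$$

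Define $Kg_{a,b+1}=-h_{a,b}$ for $b\ge1$, and let $K=0$ on the orthogonal complement of these vectors. The sequences $\tau_b$ and $b\tau_b$ decrease, and $x^{-1}\log\cosh x$ increases for $x>0$. So $\omega_{b+1}\le\omega_b$, that is, $\|g_{a,b+1}\|\ge\|g_{a,b}\|$. Therefore
$$\|K\|_4^4\le C\sum_b\sum_a\frac{b^2\tau_b^4}{\cosh^4(2a\tau_b)}\le C\sum_bb^2\tau_b^3=C\sum_b\frac1{b\log^3(b+1)}<\infty.$$

For $|t|>1$ put $G_a=\sum_{b\ge1}t^{-b}g_{a,b}$. These vectors are nonzero and orthogonal. In $T_tG_a$ the terms $h_{a,b}$ cancel, so
$$T_tG_a=G_{a+1}.$$
For large $|a|$ and $b\le|a|/\log|a|$ we have $|a|\tau_b\ge1$. Hence $\omega_b(a)\ge e^{|a|b\tau_b}\ge e^{|a|/\log|a|}$. For larger $b$ we use the factor $t^{-b}$. Together these give
$$\|G_a\|\le C\exp(-c|a|/\log|a|)\qquad(|a|\ge2).$$

For $\zeta\in\mathbb T$, the vector $k(\zeta)=\sum_a\zeta^{-a}G_a$ is nonzero and satisfies $T_tk(\zeta)=\zeta k(\zeta)$. The $n$th derivative of $k$ on the circle is $O((Cn\log n)^n)$. By the Denjoy–Carleman theorem, a vector orthogonal to $k(\zeta)$ on an arc is orthogonal to every $k(\zeta)$. So for a proper closed arc $I_0$, the closed span of $\{k(\zeta):\zeta\in I_0\}$ contains every $k(\zeta)$.

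If $T_t$ were decomposable, the vectors with local spectrum in $I_0$ would form a closed subspace [LN, Chapter 1]. This subspace would contain $k(\zeta)$ for $\zeta\notin I_0$, whose local spectrum is $\{\zeta\}$. This is a contradiction. $\square$
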